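\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\CC}{\mathsf{CC}}
\newcommand{\BO}{\mathsf{BO}}
\newcommand{\BR}{\mathsf{BR}}
\newcommand{\one}{\mathbf 1}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\srt}{\mathsf s}

\title{From Block Rank One to Polynomial-Time Decidability\\
in Complex-Weighted Counting CSP}
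\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cai and Chen proved that every counting CSP with algebraic complex weights
on a finite domain is either polynomial-time computable or
$\#\mathrm P$-hard. Their tractability criterion concerns an infinite
family of generated functions. Liu and Meng recently showed that it is
decidable, without a bound on the running time, and that it reduces to the
Block Orthogonality condition. We prove that the criterion is decidable in
deterministic polynomial time, with the domain part of the input. This is
new even for unweighted counting CSP, where Dyer and Richerby placed the
problem in $\mathrm{NP}$. We also show that purification and orthogonality
can be dropped from the criterion: it holds exactly when the absolute value
of every generated function is block-rank one. Both results extend to Lin's
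criterion for $\#\mathrm{CSP}^d$.

We express the criterion as the existence of one weight-preserving
permutation of the seventh power of the domain, and we construct this
permutation on larger and larger subdomains. The part already constructed
supplies a Mal'tsev operation, which makes the next extension an efficiently
solvable isomorphism problem. A failed extension reveals a subalgebra, a
congruence, or an abelian group, and this happens only polynomially often.
\end{abstract}

\section{Introduction}

For a finite set $\cF$ of algebraic complex-valued functions on a finite
domain $D$, the problem $\#\mathrm{CSP}(\cF)$ asks for the partition
function of an instance with constraints from $\cF$. Cai and
Chen~\cite{CC} proved that this problem is polynomial-time computable if a
criterion $\CC(\cF)$ holds, and $\#\mathrm P$-hard otherwise. The criterion
imposes the Block Orthogonality, Type Partition, and Mal'tsev polymorphism
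conditions on the infinite family $W_\cF$ of functions generated by
instances.

Liu and Meng~\cite{LM} proved that $\CC(\cF)$ is decidable and equivalent
to the Block Orthogonality condition $\BO(\cF)$ alone. Their procedure
searches exhaustively through polynomial identities and bijections between
tensor powers, and its only guarantee is termination. The complexity of the
decision problem has been unsettled even without weights. Dyer and
Richerby~\cite{DR} placed that case in $\mathrm{NP}$ and singled out its
complexity as a problem of independent interest.

We give a polynomial-time algorithm for arbitrary algebraic complex weights.
We also simplify the criterion. Write $\BR(\cF)$ for the condition that, in
every member of $W_\cF$, any two rows have disjoint supports or proportional
absolute values. The definitions and the input model are in
Section~\ref{sec:prelim}.

\begin{theorem}[Polynomial-time decidability]\label{thm:main}
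There is a deterministic polynomial-time algorithm that takes a finite
domain $D$ and a finite set $\cF$ of algebraic complex-valued functions on
$D$, and decides $\CC(\cF)$. If the criterion holds, the algorithm also
returns an operation satisfying the Mal'tsev polymorphism condition.
Moreover,
\[
 \CC(\cF)\quad\Longleftrightarrow\quad\BR(\cF).
\]
\end{theorem}

Neither the domain size nor the arities are assumed to be bounded. The
degree of the polynomial is large, and we do not try to optimize it.

Lin~\cite{Lin} proved a dichotomy for instances in which the number of
occurrences of each variable is divisible by $d$. Let $\CC^d$, $\BO^d$, and
$\BR^d$ denote the conditions above for the family $W^d_\cF$ generated by
these instances.

\begin{corollary}[Polynomial-time decidability for $\#\mathrm{CSP}^d$]
\label{cor:degree}
For each fixed $d\ge1$, the criterion $\CC^d(\cF)$ is equivalent to
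$\BR^d(\cF)$ and can be decided in deterministic polynomial time from the
tables of the functions in $\cF$.
\end{corollary}

\paragraph{From infinitely many functions to one permutation.}
Block rank one can be written as an equality between two products of seven
function values. The pinned isomorphism theorem turns this equality into
a permutation of $D^7$ that preserves a tensor power of $\cF$ and has some
prescribed values. We call such a permutation a \emph{certificate}. One
coordinate of a certificate is a Mal'tsev operation, and we derive Block
Orthogonality from it. The notion makes sense over a finite field, where
repeated summation does not cause numbers to grow
(Section~\ref{sec:certificate}).

\paragraph{From a Mal'tsev operation to an isomorphism test.}
Finding a certificate is an isomorphism problem. Suppose that we already
have a Mal'tsev operation preserving all generated supports and row
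equivalences. We then build an isomorphism greedily. Each time the
construction gets stuck, we obtain a generated function that rules out the
current partial map. This function shrinks a Mal'tsev relation or enlarges
a subgroup of a group of singly exponential order, so there are only
polynomially many restarts (Section~\ref{sec:comparison}).

\paragraph{From smaller domains to larger domains.}
The operation just assumed would itself come from a certificate. We break
this circle by induction on subdomains. To treat a subdomain $B$, we
prescribe the certificate on a quotient of $B$. The remaining choices lie
inside the blocks of the quotient, where an operation is available by
induction. We use a linear prescription when the quotient is known to be an
abelian group, and an exchange of coordinates otherwise. The first always
succeeds. If the second fails, the isomorphism test returns a function from
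which we extract new structure on $B$
(Sections~\ref{sec:quotient} and~\ref{sec:procedure}).

\paragraph{Relation to earlier effective classifications.}
Dyer and Richerby~\cite{DR} made Bulatov's unweighted
dichotomy~\cite{Bulatov} effective, and Cai, Chen, and Lu~\cite{CCL16}
extended their $\mathrm{NP}$ bound to nonnegative weights. Both papers use a
technique of Lov\'asz~\cite{Lovasz} to express a rank-one condition through
automorphisms of a power of the input. Our certificates follow this idea.
For automorphism problems, general methods give quasipolynomial
time~\cite{Babai}. Polynomial time was known for complex-weighted graph
homomorphisms with a symmetric matrix~\cite{CCL13}. For nonnegative
weights, Lin and Wang~\cite{LW} showed that block rank one in the last
variable implies block rank one for every split of the variables. We need a
complex version of that statement.

From Liu and Meng~\cite{LM} we use the implication $\BO\Rightarrow\CC$,
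their pinned version of Young's isomorphism theorem~\cite{Young}, the use of
powers to avoid cancellation, and the root-of-unity filter for degrees. We
represent relations by the frames of Bulatov and Dalmau~\cite{BD} and Dyer
and Richerby~\cite{DR}, and we sum out variables by row classes as Cai and
Chen do~\cite{CC}. Section~\ref{sec:quotient} is an algorithmic form of
classical facts about simple Mal'tsev algebras~\cite{BS,Gumm}. Passing to
the blocks of an abelian or nonabelian quotient is also a feature of Zhuk's
algorithm~\cite{Zhuk}.

The complexity of finding a Mal'tsev polymorphism of a relational structure
is discussed in~\cite{CL,BW}, and a recent preprint of Delic and
Syed~\cite{DS} announces a polynomial-time test for its existence. We do not
use that result. A polymorphism of the input supports would not suffice
here, because summation creates further relations.

\paragraph{Organization.}
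Section~\ref{sec:prelim} gives the definitions and the cited results.
Section~\ref{sec:certificate} proves the structural part of
Theorem~\ref{thm:main}. Sections~\ref{sec:comparison}
and~\ref{sec:quotient} develop two algorithmic tools, and
Section~\ref{sec:procedure} combines them. Section~\ref{sec:degree} proves
Corollary~\ref{cor:degree}.

\section{Problems and tractability conditions}\label{sec:prelim}

Let $q=|D|$. We assume $q\ge2$ and $\cF\ne\varnothing$, since otherwise all
the conditions hold trivially. An instance is a product of functions from
$\cF$ applied to tuples of variables, with repetitions allowed. The family
$W_\cF$ consists of the functions obtained from instances by retaining at
least one variable and summing over the others.

The input values lie in a number field $K=\mathbb Q(\theta)$. The input
specifies $\theta$ by the coefficients of its minimal polynomial and an
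isolating rectangle, and each value by its rational coordinates. Functions
are given by tables. Remark~\ref{rem:lists} treats lists of nonzero entries.
Adjoining $\bar\theta$ at most squares the degree, so we assume that $K$ is
closed under conjugation. Field operations and equality tests take
polynomial time~\cite{Lenstra}. The order of the group $\mu(K)$ of roots of
unity is polynomial in $[K:\mathbb Q]$.

Write $\Phi_F$ for the support of a function $F$, and $F^-$ for the function
equal to $1/F$ on $\Phi_F$ and zero elsewhere. A \emph{split} divides the
variables into row and column variables, and so presents $F$ as a matrix.
The \emph{row equivalence} of a split relates the indices of nonzero
proportional rows. A \emph{normalized row} is a nonzero row divided by its
first nonzero entry. A relation is \emph{rectangular} if, for every split,
overlapping rows have equal supports. A \emph{pp-definition} uses
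conjunction and existential quantification.

An operation $m$ is \emph{Mal'tsev} if $m(a,b,b)=m(b,b,a)=a$. We apply it to
tuples coordinatewise. Every relation that it preserves is rectangular. The
Mal'tsev polymorphism condition asks for one such operation that preserves
the support of each $F\in W_\cF$ and its row equivalence with the last
variable as column.

\begin{definition}\label{def:conditions}
Consider all $F\in W_\cF$ of arity at least two, with the last variable as
column, and all pairs of rows $u,v$ with overlapping supports.
The condition $\BR(\cF)$ holds if $|u|$ and $|v|$ are always proportional.
The condition $\BO(\cF)$ holds if every such pair satisfies the following.
\begin{enumerate}
\item The rows have a common support $C$, and $v_z=\lambda\zeta_zu_z$ on
$C$ for a scalar $\lambda$ and roots of unity $\zeta_z$.
\item Either $\zeta$ is constant, or $\sum_{z\in Z}\zeta_z=0$ for every
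class $Z$ of the equivalence relation on $C$ that relates $z,z'$ when
$u_z/u_{z'}$ is a root of unity.
\end{enumerate}
\end{definition}

This is Cai and Chen's Block Orthogonality condition, rewritten in the
unpurified values by means of~\cite[Section~F.3]{LM}. We do not need the
definition of Type Partition.

\begin{theorem}[{\cite[Theorem~1.1 and Corollary~1.2]{LM}}]\label{thm:LM}
We have $\CC(\cF)\Leftrightarrow\BO(\cF)$ and
$\CC^d(\cF)\Leftrightarrow\BO^d(\cF)$.
\end{theorem}

\begin{theorem}[{\cite{Young}, \cite[Theorem~4.2]{LM}}]\label{thm:pinned}
Let $\cH$ be a finite set of complex-valued functions on a finite set $U$.
Let $\beta,\gamma\in U^k$ each have distinct entries. If every $k$-ary
member of $W_\cH$ has the same value at $\beta$ and $\gamma$, then some
permutation of $U$ preserves all functions in $\cH$ and maps $\beta$ to
$\gamma$.
\end{theorem}

The cited theorem matches the pins up to twins, that is, up to elements
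that no function in $\cH$ distinguishes in any position. As the entries are
distinct, a permutation within twin classes makes the match exact.

\section{From block rank one to a finite certificate}\label{sec:certificate}

In this section, functions take values either in $\mathbb C$ or in a finite
field $\FF_{p^2}$ with conjugation $\bar c=c^p$. Put $\|c\|=c\bar c$.

\subsection{Compatible operations}

A Mal'tsev operation $m$ is \emph{compatible} with a class of functions if
it preserves the support of every member and its row equivalence for every
split. A \emph{character} of a relation preserved by $m$ is a nowhere-zero
function $\chi$ on it with
\[
 \chi(m(x,y,z))=\chi(x)\chi(y)^{-1}\chi(z).
\]

\begin{lemma}\label{lem:characters}
Let $m$ be compatible with a class closed under products, in which
variables may be named arbitrarily. Let $F$ be a member, and fix a split.
\begin{enumerate}
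\item The ratio of two overlapping columns, or of two overlapping rows, is
a character of their common support.
\item The number of normalized rows is at most the number of columns.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x,y,z$ index rows with the same nonempty support, and put
$H((x,x'),\cdot)=F(x,\cdot)F(x',\cdot)$. The row equivalence of $H$ contains
\[
 ((x,y),(y,x)),\qquad((y,y),(y,y)),\qquad((z,y),(z,y)).
\]
Applying $m$ shows that $F(m(x,y,z),\cdot)F(y,\cdot)$ is a nonzero multiple
of $F(z,\cdot)F(x,\cdot)$. Dividing the entries in two columns proves~(1)
for columns. Exchanging the split proves it for rows.

Fix a row with support $C$ and an element $o\in C$. Divide each row with
support $C$ by the fixed row, and scale it to have value one at $o$. By~(1),
the resulting functions are multiplicative for the product
$a\cdot b=m(a,o,b)$. Distinct nowhere-zero multiplicative functions are
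linearly independent by Dedekind's argument, which does not use
associativity. Hence at most $|C|$ normalized rows have support $C$.
Different supports are disjoint, so~(2) follows.
\end{proof}

\subsection{Certificates}

For seven scalars, put
$\langle c^l\rangle_l=c^1c^2c^3c^4c^5\,\overline{c^6}\,\overline{c^7}$.
Superscripts index the entries of a $7$-tuple. For a function $F$ on $D$,
define a function of the same arity on $D^7$ by
\[
 F^\otimes(t_1,\dots,t_r)=\langle F(t_1^l,\dots,t_r^l)\rangle_l .
\]
The map $F\mapsto F^\otimes$ commutes with products, summation over a
variable, conjugation, and $F\mapsto F^-$.

\begin{definition}[Certificate]
A \emph{certificate} for $\cF$ is a permutation $\sigma$ of $D^7$ that
preserves $f^\otimes$ for every $f\in\cF$ and satisfies, for all
$a,b\in D$,
\begin{equation}\label{eq:pins}
\begin{aligned}
 \sigma(a,a,b,a,b,a,b)&=(a,a,b,a,b,a,b),\\
 \sigma(a,b,b,a,b,a,b)&=(a,b,b,b,a,b,a).
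\end{aligned}
\end{equation}
\end{definition}

We will also use partial certificates. Let $X\subseteq D^7$ be a union of
sets $C^7$ that contains all constant tuples. Let $\sigma$ be a permutation
of $X$ satisfying \eqref{eq:pins} for arguments in $X$. A set $C\subseteq D$
is a \emph{domain} of $\sigma$ if $C^7\subseteq X$ and $\sigma(C^7)=C^7$. A
function $F$ on a product of domains is \emph{invariant} if $\sigma$
preserves $F^\otimes$. A relation is invariant if its indicator is. Define
\[
 m_\sigma(a,b,c)=\sigma(a,b,c,a,c,a,c)^5 ,
\]
the fifth entry of the image.

Given a split, row indices $x_0,x_1$, and column indices $z_0,z_1$, put
\begin{gather*}
 \xi_1=(x_0,z_0),\quad\xi_2=(x_0,z_1),\quad
 \xi_3=(x_1,z_1),\quad\xi_4=(x_1,z_0),\\
 (\eta^l)_l=(\xi_1,\xi_2,\xi_3,\xi_1,\xi_3,\xi_1,\xi_3),\qquad
 (\tilde\eta^l)_l=(\xi_1,\xi_2,\xi_3,\xi_2,\xi_4,\xi_2,\xi_4).
\end{gather*}
The equality $\langle F(\eta^l)\rangle_l=\langle F(\tilde\eta^l)\rangle_l$
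is the same as
\begin{equation}\label{eq:rank}
 F(\xi_1)F(\xi_2)F(\xi_3)
 \bigl(\|F(\xi_1)F(\xi_3)\|-\|F(\xi_2)F(\xi_4)\|\bigr)=0 .
\end{equation}

\begin{lemma}\label{lem:invariant}
For $\sigma$ as above, the following hold.
\begin{enumerate}
\item Invariant functions include the constants and are closed under
products, summation, conjugation, and $F\mapsto F^-$.
\item Invariant relations include equality, the singletons, and the
supports and row equivalences of invariant functions. They are closed under
pp-definitions.
\item The operation $m_\sigma$ is Mal'tsev on each domain and preserves
every invariant relation. It is therefore compatible with the invariant
functions.
\item Every invariant function satisfies \eqref{eq:rank} for every split.
\end{enumerate}
\end{lemma}

\begin{proof}
Part~(1) holds because $F\mapsto F^\otimes$ commutes with these operations
and $\sigma$ permutes the range of each summation. A relation $R$ is
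invariant exactly when $\sigma$ permutes $R^7$. This property is preserved
by conjunction and projection, and it holds for equality and for supports.
It holds for singletons because $\sigma$ fixes constant tuples. A row of
$F^\otimes$ is a tensor product of seven rows of $F$ or $\overline F$. Two
such products are nonzero and proportional exactly when all seven pairs of
factors are. Since $\sigma$ permutes the columns of $F^\otimes$, row
equivalence is invariant. This proves~(2).

The Mal'tsev identities are the fifth entries of \eqref{eq:pins}. If
$x,y,z\in R$, then $(x,y,z,x,z,x,z)\in R^7$, so the fifth entry of its image
lies in $R$. This proves~(3). Finally, $\sigma$ maps $(\eta^l)_l$ to
$(\tilde\eta^l)_l$, by the first line of \eqref{eq:pins} on row variables
and the second on column variables. This proves~(4).
\end{proof}

If $\alpha$ is an invariant equivalence relation on a domain $B$, then
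$\sigma$ induces a permutation of $(B/\alpha)^7$ satisfying \eqref{eq:pins}.
We therefore allow variables to range over such quotients.
Lemma~\ref{lem:invariant} holds for them with the same proof, and the graph
of the quotient map is invariant.

\begin{theorem}[Structural characterization]\label{thm:structure}
For a finite set $\cF$ of algebraic complex-valued functions, $\CC(\cF)$,
$\BR(\cF)$, and the existence of a certificate are equivalent.
\end{theorem}

\begin{proof}
The implication $\CC\Rightarrow\BR$ is immediate from
Definition~\ref{def:conditions}.

\emph{From $\BR$ to a certificate.}
For each $F\in W_\cF$, simultaneous Dirichlet approximation gives
arbitrarily large $e$ for which all nonzero values of the entrywise power
$F^e$ have argument in $[-\pi/3,\pi/3]$. Also $F^e\in W_\cF$, by gluing $e$
copies of an instance. Sums of such values do not cancel. Hence generated
supports are closed under conjunction and projection.

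We first prove that every generated support $R$ is rectangular, by induction
on the number of column variables. The case of one variable follows from
$\BR$. Suppose that $R$ contains $(x,z,c)$, $(x,w,c')$, and $(y,w,c')$, where
$c,c'$ are the values of the last column variable. The generated support
\[
 R'(u,u',v)\iff\exists t\;R(u,v,t)\wedge R(u',v,t)
\]
contains $(x,x,z)$, $(x,x,w)$, and $(x,y,w)$. By induction it contains
$(x,y,z)$. Thus the rows $(x,z)$ and $(y,z)$ of $R$ overlap when only the
last variable is the column. They are then equal, so $(y,z,c)\in R$.

We next prove, by induction on the arity, that $\log|F|$ lies in the real
vector space $\mathcal U$ of sums of unary functions on $\Phi_F$. Arity one
is trivial. By $\BR$, we can write $\log|F(x,z)|=\alpha(x)+u(z)$ on
$\Phi_F$, where $z$ is the last variable. For $e$ as above, put
$H_e(x)=\sum_zF(x,z)^e$. Its modulus is within a factor of two of
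$\sum_z|F(x,z)|^e$. The support of row $x$ is determined by any one of its
elements. Hence, for some unary function $u_e$,
\[
 \bigl|\log|H_e(x)|-e\alpha(x)-u_e(z)\bigr|\le\log2
 \qquad((x,z)\in\Phi_F).
\]
By induction $\log|H_e|\in\mathcal U$. Dividing by $e$ and letting $e$ grow
gives $\alpha\in\mathcal U$, as required.

These two facts imply \eqref{eq:rank} for every $F\in W_\cF$ and every
split. Let $\beta$ list the distinct tuples on the left of \eqref{eq:pins},
and let $\gamma$ list their prescribed images, which are also distinct.
The functions generated by $\{f^\otimes:f\in\cF\}$ have the form
$F^\otimes$ with $F\in W_\cF$. Their values at $\beta$ and $\gamma$ are
$\langle F(\eta^l)\rangle_l$ and $\langle F(\tilde\eta^l)\rangle_l$ for a
fixed split and fixed indices. Theorem~\ref{thm:pinned} gives a
certificate.

\emph{From a certificate to $\CC$.}
All members of $W_\cF$ are invariant. Let $u,v$ be overlapping rows of such
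a member $F$, with common support $C$. By Lemma~\ref{lem:characters},
$v=\lambda\zeta u$ for a character $\zeta$ that takes the value one. The
image of $\zeta$ is finite and closed under multiplication, so it consists
of roots of unity. Suppose that $\zeta$ is not constant.

Let $e=|\mu(K)|$. For $k\in\ZZ$, let $w$ be the invariant unary function
equal to $u^{ek}$ on $C$ and zero elsewhere, and put
$c_j(k)=\sum_{z\in C}u_z^{ek}\zeta_z^j$. The invariant function
$H(x,y)=\sum_zw(z)F(x,z)F^-(y,z)$ has a $2\times2$ submatrix with diagonal
entries $c_0,c_0$ and off-diagonal entries $\lambda c_1,\lambda^{-1}c_{-1}$.
Equation~\eqref{eq:rank} gives
\[
 c_0^2\,c_1\,\bigl(|c_0|^4-|c_1c_{-1}|^2\bigr)=0\qquad(k\in\ZZ).
\]
The numbers $u_z^e$ and $\overline{u_z}^{\,e}$ generate a torsion-free group
$\Gamma$. The sequences $k\mapsto\gamma^k$ with $\gamma\in\Gamma$ are
linearly independent. Their span is therefore a Laurent polynomial ring,
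which has no zero divisors. At $k=0$ we have $c_0=|C|>|c_{\pm1}|$, so
neither $c_0$ nor the last factor vanishes identically. Hence $c_1(k)=0$
for all $k$. Comparing coefficients gives $\sum_{z:\,u_z^e=\gamma}\zeta_z=0$
for each $\gamma$. These are the sums in Definition~\ref{def:conditions}.
Thus $\BO(\cF)$ holds, and Theorem~\ref{thm:LM} gives $\CC(\cF)$.
\end{proof}

\subsection{Passing to a finite field}

\begin{lemma}\label{lem:field}
In polynomial time, one can compute a polynomially bounded prime $p>q^7$
and a set of $\FF_{p^2}$-valued functions on $D$ that has exactly the same
certificates as $\cF$.
\end{lemma}

\begin{proof}
Let $V$ be the set of nonzero input values. Call a pair
$(a,b)\in V^7\times V^7$ \emph{true} if
$\langle a^l\rangle_l=\langle b^l\rangle_l$, and \emph{false} otherwise. A
map $\chi:V\to\FF_{p^2}^\times$ is \emph{consistent} if
$\langle\chi(a^l)\rangle_l=\langle\chi(b^l)\rangle_l$ for every true pair.
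It \emph{separates} a false pair if this equality fails for that pair. In
terms of exponents of a generator of $\FF_{p^2}^\times$, consistency is a
homogeneous linear system modulo $p^2-1$. We can compute generators of its
solution group in time polynomial in $p$ and the input size~\cite{KB}.

Try the primes $p>q^7$ in order until every false pair is separated by some
generator. Output the functions $\chi\circ f$, where $f\in\cF$,
$\chi(0)=0$, and $\chi$ is a generator or the constant map one. Two entries
of $f^\otimes$ are equal exactly when the corresponding entries of every
$(\chi\circ f)^\otimes$ are equal. So the certificates are the same.

It remains to bound $p$. The numbers $v/|v|$ with $v\in V$ have squares in
$K$. They therefore generate a group $\ZZ^r\times Z$, where $Z$ is cyclic of
order dividing $w=2|\mu(K)|$. Fix a false pair.

Suppose first that its two products have different moduli. The numbers
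$y_v=\log|v|$ satisfy $\sum_ly_{a^l}=\sum_ly_{b^l}$ for every true pair, and
violate this equation for the false pair. By Cramer's rule, some integer
solution of polynomial bit length also violates it, say by $n\ne0$. If a
prime $\ell\nmid n$ divides $p-1$, take $\omega\in\FF_p$ of order $\ell$.
Then $\chi(v)=\omega^{y_v}$ is consistent and separates the pair.

Suppose next that the phases of the products differ in the factor $\ZZ^r$.
The same argument applies to the system with signs $(+,+,+,+,+,-,-)$. We now
use a prime $\ell'\nmid n$ dividing $p+1$ and an element $\omega$ of order
$\ell'$, so that $\bar\omega=\omega^{-1}$. In the remaining case the phases
differ in $Z$. If $w\mid p+1$, project to $Z$ and embed it in the subgroup
of order $p+1$.

Only polynomially many integers $n$ occur. Hence there are distinct
polynomially bounded primes $\ell,\ell'>\max(q^7,w)$ dividing none of them.
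Linnik's theorem~\cite{Linnik} bounds the least prime in a reduced residue
class by a polynomial in the modulus. It gives a polynomially bounded prime
$p$ with $p\equiv1\pmod\ell$ and $p\equiv-1\pmod{w\ell'}$. The search stops
at this prime at the latest.
\end{proof}

From here until the proof of Theorem~\ref{thm:main}, all functions take
values in $\FF_{p^2}$, and running times may depend polynomially on $p$.

\section{Comparing two interpretations}\label{sec:comparison}

Let $\cH$ be a family of functions on a set $U$ with $|U|=N<p$, given by
tables, and fix a finite set of sort names. An \emph{interpretation} assigns
a nonempty subset of $U$, called a \emph{sort}, to each name. Its
\emph{generated functions} are obtained from constants, equality, and $\cH$
by products and summation, with each variable ranging over a sort. They
include $F^-=F^{p^2-2}$ and $\one_{\Phi_F}=F^{p^2-1}$ for each generated
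$F$. Since $N<p$, they also include the indicators of all relations
pp-defined from generated supports.

We always assume that an interpretation comes with the table of an operation
$m$ that is Mal'tsev on each sort and compatible with the generated
functions.

\subsection{Frames and programs}

A \emph{fork} of an $n$-ary relation $R$ is a triple $(i,a,b)$ such that two
tuples of $R$ agree before position $i$ and have entries $a,b$ at that
position. We allow $a=b$. A \emph{frame} is a subset of $R$ of size at most
$2nN^2$ with the same forks.

\begin{lemma}[\cite{BD,DR}]\label{lem:frames}
A frame generates $R$ under every Mal'tsev operation that preserves $R$.
In particular, a strictly decreasing chain of $n$-ary relations preserved by
$m$ has at most $nN^2+1$ members. Given $m$ and frames of relations that it
preserves, one can test membership in polynomial time. One can also compute
in polynomial time a frame of any relation pp-defined from these relations,
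equality, singletons, and listed relations preserved by $m$.
\end{lemma}

For the last statement, form a product with the free variables first, impose
equalities one at a time by the Bulatov--Dalmau procedure, and project to
the initial coordinates. The procedure is polynomial in the domain size when
$m$ is supplied.

\begin{lemma}\label{lem:rows}
Let $F(x,y)$ be generated, with one column variable $y$. Given a frame of
$\Phi_F$ and an oracle for $F$, one can compute in polynomial time the set
$Q$ of normalized rows and a frame of the graph of the map $\rho$ that sends
$x$ to its normalized row. Afterwards $\rho$ can be evaluated, and a frame
of the support of $\sum_yF$ computed, without the oracle.
\end{lemma}

\begin{proof}
The operation $m$ induces an operation on $Q$ that is preserved by $\rho$,
and $|Q|\le N$ by Lemma~\ref{lem:characters}. Take a frame $\Sigma$ of the
domain of $\rho$. Keep one representative for each row found on $\Sigma$,
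and apply $m$ to triples of representatives until no new row appears. Since
$\Sigma$ generates the domain, this finds $Q$ and its operation. The pairs
$(x,\rho(x))$, for $x$ in $\Sigma$ or among the representatives, contain a
frame of the graph. Membership tests now evaluate $\rho$. The support of
$\sum_yF$ is the union of the fibers of $\rho$ over rows with nonzero sum.
It is preserved by $m$, so this set of rows is preserved by the operation on
$Q$. Lemma~\ref{lem:frames} gives its frame.
\end{proof}

The functions used in our isomorphism test may need exponentially large
instances. We store them in a shared form. Fix variables $x_1,\dots,x_N$
with sort names. A \emph{program} is a list of functions, some of which are
marked as \emph{tests}. A member of \emph{level} $k$ has arguments
$x_1,\dots,x_k$. A member of level $N$ is a function from $\cH$ applied to
some of these variables. A member of level $k<N$ has the form
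\begin{equation}\label{eq:program}
 G=\sum_{x_{k+1}}\one_P\,F,\qquad F=\prod_iG_i^{e_i}.
\end{equation}
Here $G_i$ ranges over \emph{all} earlier tests of level $k+1$, and
$1\le e_i\le p^2-1$. The relation $P$ is given by a pp-definition from
equality and supports of earlier members.

\begin{lemma}\label{lem:programs}
Given a program and an interpretation, one can compute in polynomial time
frames for the supports of all members and all summands in
\eqref{eq:program}, the normalized rows of the summands, and the value of
any member at any point.
\end{lemma}

\begin{proof}
Process the list in order. For each member \eqref{eq:program}, we store
frames of $\Phi_G$, $P$, and the support of $\one_PF$. We also store the
data of Lemma~\ref{lem:rows} for $F$ and $\one_PF$. If $F(x,y)\ne0$ and $r$
is the normalized row of $F$ at $x$, then
\begin{equation}\label{eq:evaluate}
 G(x)=F(x,y)\sum_{y'}\one_P(x,y')\,\frac{r(y')}{r(y)}.
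\end{equation}

Suppose that the first $j$ tests of level $k$ have been processed and are
all nonzero at $x$. We compute all $j$ values with a single recursive call.
Choose $y$ for which the summand of the $j$th test is nonzero at $(x,y)$.
All tests of level $k+1$ that precede it are nonzero there, and we compute
their values recursively. Their product $F(x,y)$ is then known and nonzero
for each of the $j$ tests, so \eqref{eq:evaluate} applies to each. At level
$N$ we read the values from the tables. The recursion follows a single path
and takes polynomial time. An individual member is evaluated in the same
way, after a membership test in its support.

To process a new member, Lemma~\ref{lem:frames} gives frames of $P$,
$\Phi_F$, and their intersection. The procedure just described evaluates
$F$, and Lemma~\ref{lem:rows} supplies the remaining data.
\end{proof}

\subsection{The isomorphism test}

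Let $\cA,\cB$ be two interpretations of the same sort names. We indicate
them by superscripts. Suppose that each $u\in U$ is given names
$\srt(u),\srt'(u)$ with $u\in\srt(u)^\cA$ and $u\in\srt'(u)^\cB$. Enumerate
$U=\{a_1,\dots,a_N\}$, and give $x_i$ the name $\srt(a_i)$. Write
$\mathbf a_k=(a_1,\dots,a_k)$.

\begin{theorem}[Comparison]\label{thm:comparison}
Let $k_0\ge1$ and $b_i\in\srt(a_i)^\cB$ for $i\le k_0$. In polynomial time,
one can find one of the following.
\begin{enumerate}
\item A permutation of $U$ that preserves all functions in $\cH$ and maps
$a_i$ to $b_i$ for $i\le k_0$.
\item A program and a function $G(x_1,\dots,x_{k_0})$ with
$G^\cA(\mathbf a_{k_0})\ne G^\cB(b_1,\dots,b_{k_0})$. Here $G$ is a member
of the program, or the indicator of a relation pp-defined from equality and
supports of members.
\end{enumerate}
\end{theorem}

\begin{proof}
We maintain a program in which every test of level $k$ is nonzero at
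$\mathbf a_k$ in $\cA$. Initially it consists of the level-$N$ tests
$h(x_{i_1},\dots,x_{i_r})$ with $h\in\cH$ and
$h(a_{i_1},\dots,a_{i_r})\ne0$.

We also maintain a conjunction $\Psi$, initially empty, of supports of
members. Its variables are $y_u$ for $u\in U$, with names $\srt'(u)$. The
assignment $y_u=u$ will always satisfy $\Psi$ in $\cB$. For a tuple
$\mathbf b=(b_1,\dots,b_k)$ with $b_i\in\srt(a_i)^\cB$, define
\[
 P_{\mathbf b}(x_1,\dots,x_k)\iff
 \exists(y_u)_{u\in U}\ \ \Psi\wedge\bigwedge_{i\le k}x_i=y_{b_i}.
\]
Then $\mathbf b\in P_{\mathbf b}^\cB$. Call $\mathbf b$ \emph{admissible} if
$\mathbf a_k\in P_{\mathbf b}^\cA$ and $G^\cB(\mathbf b)=G^\cA(\mathbf a_k)$
for every test $G$ of level $k$. Lemma~\ref{lem:programs} decides
admissibility.

If the prescribed tuple $(b_1,\dots,b_{k_0})$ is not admissible, we have
outcome~(2). Otherwise extend it greedily through admissible tuples. Suppose
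that we reach length $N$. The condition
$\mathbf a_N\in P^\cA_{\mathbf b}$ makes the $b_i$ distinct, so
$a_i\mapsto b_i$ is a permutation. It preserves the nonzero values of each
$h\in\cH$. It therefore permutes the support of $h$ and preserves the zeros
too. This is outcome~(1).

\emph{When the extension gets stuck.}
Suppose that an admissible $\mathbf b$ of length $k<N$ has no admissible
extension. Let $Y_\cA$ be the set of tuples $(\mathbf a_k,y)$ at which all
tests of level $k+1$ are nonzero in $\cA$. Define $Y_\cB$ in the same way
from $\mathbf b$ and $\cB$. On the disjoint union of these sets, consider
the tests of level $k+1$ and the indicators of the relations
$P_{(\mathbf b,y)}$. Call these functions \emph{features}.

Each point of $Y_\cB$ is inadmissible, so some feature distinguishes it from
$\mathbf a_{k+1}\in Y_\cA$. Let $E\subseteq Y_\cA$ be the set of points that
agree with $\mathbf a_{k+1}$ on all features. Up to a nonzero scalar,
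$\one_E$ is a product of at most $2N$ factors $\gamma-c$, with $\gamma$ a
feature and $c$ a constant. Put
$\Lambda(\phi)=\sum_{Y_\cA}\phi-\sum_{Y_\cB}\phi$. Then
$\Lambda(\one_E)=|E|\ne0$, because $N<p$. Expand the factors one at a time,
each time keeping a term on which $\Lambda$ is nonzero. We obtain a monomial
in the features on which $\Lambda$ is nonzero. Choose the exponents of all
the tests in $\{1,\dots,p^2-1\}$ without changing them modulo $p^2-1$.
Summing over $x_{k+1}$ gives a function $G$ of the form \eqref{eq:program}
with $G^\cA(\mathbf a_k)\ne G^\cB(\mathbf b)$.

Append $G$ to the program. If $G^\cA(\mathbf a_k)\ne0$, mark it as a test.
Otherwise $G^\cB(\mathbf b)\ne0$, and we add the conjunct
$\Phi_G(y_{b_1},\dots,y_{b_k})$ to $\Psi$. Then restart from the prescribed
tuple.

\emph{The number of restarts.}
A new conjunct excludes the solutions of $\Psi$ in $\cA$ with $y_{b_i}=a_i$
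for $i\le k$. Such a solution existed by admissibility. By
Lemma~\ref{lem:frames}, only polynomially many conjuncts are added.

Fix a level $k$, and let $R$ be the common support in $\cB$ of its tests.
Again $R$ shrinks only polynomially often. Let $\mathcal W(R)$ be the
multiplicative group of generated functions in $\cB$ with support exactly
$R$. While $R$ is unchanged, each test gives an element
$\one_RG^\cB/G^\cA(\mathbf a_k)$ of this group. The element given by a new
test differs from one at $\mathbf b\in R$, where all earlier elements equal
one. So each new test at least doubles the subgroup they generate.

It remains to bound $\log|\mathcal W(R)|$ by a polynomial. For unary $R$
this is clear. Otherwise let $R'$ be the projection that omits the last
variable. Sending $F$ to its normalized-row map on $R'$ is a group
homomorphism. Such a map is determined by its set of at most $N$ rows, the
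induced operation on that set, and its values on a fixed frame of $R'$.
Hence the logarithm of the size of the image is polynomially bounded. A
function in the kernel does not depend on the last variable within $R$. It
is then given by $(\sum_yF)(\sum_y\one_R)^-\in\mathcal W(R')$. Induction on
the arity proves the bound.

Thus there are polynomially many restarts. The program has polynomial size,
and every step takes polynomial time.
\end{proof}

\section{Invariant relations on a quotient}\label{sec:quotient}

Assume that $\cF$ has a certificate $\sigma^*$, which is unknown to the
algorithm. From now on, \emph{invariant} refers to $\sigma^*$ unless we say
otherwise, and $m^*=m_{\sigma^*}$. Let $S=B/\alpha$, where $B$ and $\alpha$
are invariant and $|S|\ge2$. A \emph{discovery} is one of the following:
\begin{itemize}
\item an invariant equivalence relation on $S$ other than equality and $S^2$;
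\item an abelian group structure on $S$ for which $m^*(a,b,c)=a-b+c$ and the
graph of this operation is invariant.
\end{itemize}
Call $T\subseteq S^J$ a \emph{product of diagonals} if, for some
$I\subseteq J$, it projects bijectively onto $S^I$ and every other
coordinate is obtained from one coordinate in $I$ by a permutation of $S$.
We represent $T$ by $I$ and these permutations, and identify it with $S^I$.

For an invariant equivalence relation $\theta$ on a product of two sets, we
have
\begin{equation}\label{eq:translate}
 (x,y)\mathrel\theta(x,y')\quad\Longrightarrow\quad
 (x',y)\mathrel\theta(x',y').
\end{equation}
Indeed, $m^*((x',y),(x,y),\cdot)$ maps the first pair to the second. In
particular, an invariant equivalence relation on $S^I$ induces the same
relation on all lines parallel to a given axis.

\begin{lemma}\label{lem:listed}
Let $R\subseteq S^n$ be a listed invariant relation whose projection to each
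coordinate is $S$. In polynomial time, one can make a discovery or represent
$R$ as a product of diagonals.
\end{lemma}

\begin{proof}
Greedily choose a maximal set $I$ such that $R$ projects onto $S^I$. Let
$j\notin I$. Relate two values of coordinate $j$ if they occur with the same
assignment to $I$. This relation is pp-definable, and rectangularity makes
it an equivalence relation. It is not $S^2$, by the maximality of $I$. So
either we have a discovery, or coordinate $j$ is a function $h:S^I\to S$
with invariant graph.

The kernel of $h$ on each axis is invariant. Unless one of these kernels is
a discovery, $h$ is constant or bijective in each direction. At least one
direction is bijective, since $h$ is onto. If there is exactly one, then
coordinate $j$ has the required form.

Otherwise fix all but two bijective directions. We obtain $h:S^2\to S$ with
invariant graph that is bijective in each argument. For $b,c,u\in S$, there
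is a unique $v$ with $h(b,v)=h(c,u)$, and then
\[
 h(m^*(a,b,c),u)=m^*\bigl(h(a,v),h(b,v),h(c,u)\bigr)=h(a,v).
\]
Hence the formula $\exists u,v\;h(b,v)=h(c,u)\wedge h(e,u)=h(a,v)$ defines
$e=m^*(a,b,c)$. So the graph of $m^*$ on $S$ is invariant, and we can
compute it. A Mal'tsev operation that preserves its own graph equals
$a-b+c$ for the abelian group with an arbitrary zero $o$ and addition
$m^*(a,o,b)$~\cite{Gumm}. This is a discovery.
\end{proof}

\begin{lemma}\label{lem:index}
Let $\psi$ be a function on $S^I$, given by an oracle, with invariant kernel
and at most $M$ values. In time polynomial in $M$, $|I|$, and $|S|$, one can
make a discovery or find $L\subseteq I$ such that
\[
 \psi(s)=\psi(s')\iff s_L=s'_L .
\]
In the second case $|S|^{|L|}\le M$.
\end{lemma}

\begin{proof}
Compute the kernel of $\psi$ on one line in each direction. Unless we make a
discovery, each restriction is constant or injective. Let $L$ be the set of
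injective directions. By \eqref{eq:translate}, $\psi$ is independent of the
other coordinates.

Add the elements of $L$ one at a time to a set $L'$. At each step, list the
kernel $E$ of $\psi$ on $S^{L'}$, with the other coordinates fixed. Continue
while $E$ is equality, so that $|S|^{|L'|}\le M|S|$ throughout. If $E$ is
equality for $L'=L$, we are done.

Otherwise $E\subseteq S^{L'}\times S^{L'}$ is a reflexive invariant relation
different from equality. A reflexive product of diagonals can only tie a
coordinate on the left to the same coordinate on the right, and only by the
identity. It thus expresses agreement on a subset of $L'$. As $\psi$ is
injective in each direction of $L'$, the relation $E$ is not of this form.
Lemma~\ref{lem:listed} makes a discovery.
\end{proof}

\section{From partial certificates to the decision procedure}
\label{sec:procedure}

\subsection{States and stages}

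The algorithm maintains a \emph{state}. For each $t\in D^7$, the state
contains a set $D_t\subseteq D$ with $t\in D_t^7$. For each set $B$ with
$|B|\ge2$ that has occurred as some $D_t$, it contains a partition
$\alpha_B$ with at least two blocks, and possibly an abelian group structure
on $B/\alpha_B$. A set occurring for the first time receives the partition
into singletons.

The \emph{known sets} are the current sets $D_t$ and the blocks of their
partitions. The state is \emph{closed} if $D_t\subseteq C$ whenever $C$ is
known and $t\in C^7$. It is \emph{sound} if all its sets and partitions are
invariant and all its group structures are discoveries. A \emph{refinement}
replaces some $D_t$ by a proper subset, makes some $\alpha_B$ strictly
coarser, or records a group structure. A discovery on $B/\alpha_B$ gives a
sound refinement.

Fix a closed state. List the distinct sets $D_t$ of size at least two as
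$B_1,\dots,B_n$, in order of nondecreasing size. Let $X_0$ be the set of
constant tuples, and put $X_i=X_{i-1}\cup B_i^7$. Then $X_n=D^7$. Closure
gives two properties:
\begin{equation}\label{eq:smaller}
\begin{gathered}
 D_t^7\subseteq X_{i-1}\quad\text{if }t\in X_i\text{ and }D_t\ne B_i,\\
 C^7\subseteq X_{i-1}\quad\text{for every block }C\text{ of }\alpha_{B_i}.
\end{gathered}
\end{equation}
Indeed, each $t\in B_j^7$ has $D_t=B_j$ or $|D_t|<|B_j|$, and each
$t\in C^7$ has $D_t\subseteq C$.

Let $\cF^+$ consist of $\cF$ and the indicators of the known sets. A
\emph{partial certificate} on $X_i$ is a permutation of $X_i$ that preserves
$f^\otimes$ for all $f\in\cF^+$ and satisfies \eqref{eq:pins} for arguments
in $X_i$. The identity is a partial certificate on $X_0$.

\begin{proposition}[Extension]\label{prop:extension}
Suppose that $\cF$ has a certificate and that the state is closed and sound.
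Given a partial certificate on $X_{i-1}$, one can compute in polynomial time
either a partial certificate on $X_i$ or a sound refinement.
\end{proposition}

The proof occupies the next three subsections. Write $B=B_i$ and
$S=B/\alpha_B$. By \eqref{eq:smaller}, the blocks of $\alpha_B$ and the sets
$D_t\ne B$ with $t\in X_i$ are domains of the given partial certificate. We
call them \emph{small domains}. Lemma~\ref{lem:invariant} supplies an
explicit operation $m$ compatible with all functions generated from $\cF^+$
with variables ranging over small domains.

\subsection{Prescribing the quotient}

We choose a permutation $\pi$ of $S^7$ satisfying \eqref{eq:pins}. If a
group structure on $S$ is recorded, put
\begin{equation}\label{eq:linear}
\begin{gathered}
 \pi(v)=(v^1-\lambda,\ v^2+\lambda,\ v^3,\ v^4-\delta,\ v^5+\delta,\
 v^6-\delta,\ v^7+\delta),\\
 \lambda=(v^5-v^7)-(v^4-v^6),\qquad\delta=v^1-v^2-\lambda .
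\end{gathered}
\end{equation}
This is an Eichler transformation for the quadratic form with signs
$(+,+,+,+,+,-,-)$. It is a permutation because $\lambda$ and $\delta$ can be
recovered from $\pi(v)$. If no group structure is recorded, let $\pi$
exchange $(a,b,b,a,b,a,b)$ with $(a,b,b,b,a,b,a)$ for all $a,b\in S$, and
fix every other tuple.

Apply Theorem~\ref{thm:comparison} with $U=X_i$ and
$\cH=(f^\otimes:f\in\cF^+)$, using the following sorts. If $D_t\ne B$, then
$\srt(t)=\srt'(t)$ is interpreted as $D_t^7$ on both sides. If $D_t=B$, let
$\bar t\in S^7$ be the tuple of blocks containing the entries of $t$, and
put $\srt(t)=\bar t$ and $\srt'(t)=\pi^{-1}(\bar t)$. Let $J\subseteq S^7$
be the set of names that arise in this way. Interpret $j\in J$ in $\cA$ as
the product of its seven blocks, and in $\cB$ as the product of the seven
blocks of $\pi(j)$.

Every sort is a product of seven small domains. Every generated function is
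therefore a tensor product of seven functions generated on small domains,
two of them conjugated. So $m$, acting coordinatewise, is compatible with
both interpretations. As the prescribed part, take all instances of
\eqref{eq:pins} in $X_i$. Their images lie in the required sorts because
$\pi$ satisfies \eqref{eq:pins}.

Outcome~(1) of Theorem~\ref{thm:comparison} is a partial certificate on
$X_i$. Suppose that we get outcome~(2). For $s\in S^J$, interpret its
program on $D$: replace $f^\otimes$ by $f$, each sort $D_t^7$ by $D_t$, and
each name $j\in J$ by the block $s_j$. We obtain a function
\[
 G(x,z;s),
\]
which we extend by zero outside the sorts. Here $x$ collects the variables
pinned by the first line of \eqref{eq:pins}, and $z$ collects the other
pinned variables. This function has two useful properties. For each fixed
$s$, Lemma~\ref{lem:programs} applies with the operation $m$. As a function
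of all its arguments, including $s$, it is invariant, by soundness and
Lemma~\ref{lem:invariant}.

Define $s^l,\tilde s^l\in S^J$ by $s^l_j=j^l$ and
$\tilde s^l_j=\pi(j)^l$. Outcome~(2) says that, for suitable
$x_0,x_1,z_0,z_1$, the equality
\begin{equation}\label{eq:goal}
 \langle G(\eta^l;s^l)\rangle_l
 =\langle G(\tilde\eta^l;\tilde s^l)\rangle_l
\end{equation}
fails. In particular, at least one of its sides is nonzero. We show that
this is impossible for an abelian quotient, and that it yields a refinement
otherwise.

\subsection{An abelian quotient}

\begin{lemma}
If a group structure on $S$ is recorded, then \eqref{eq:goal} holds.
\end{lemma}

\begin{proof}
Let $R=\Phi_G$ and $R_\xi=\{s:G(\xi;s)\ne0\}$. The operation $m^*$ preserves
$R$ and acts on $S^J$ as $a-b+c$. Hence the nonempty sets $R_\xi$ are cosets
of a single subgroup $A\le S^J$. Define $\lambda,\delta\in S^J$ from
$(s^l)_l$ by \eqref{eq:linear}, and put
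\[
 g=s^4-s^6=\tilde s^4-\tilde s^6,\qquad
 g'=s^5-s^7=\tilde s^5-\tilde s^7 .
\]
The nonzero side of \eqref{eq:goal} shows that $g,g'\in A$, so
$\lambda=g'-g\in A$. Its first two factors give
$R_{\xi_1}=R_{\xi_2}+\delta$. Since $\xi_4=m^*(\xi_1,\xi_2,\xi_3)$, we also
have $R_{\xi_4}=R_{\xi_3}+\delta$. It follows that all fourteen factors in
\eqref{eq:goal} are nonzero. Call them $c^l$ on the left and $\tilde c^l$ on
the right.

The graph of addition is invariant. Applying \eqref{eq:rank} to
$G(x,z;a+b)$, with rows $(x,a)$ and columns $(z,b)$, gives
\[
 \|G(\xi_1;s^6)\,G(\xi_3;s^7)\|
 =\|G(\xi_2;s^6-\delta)\,G(\xi_4;s^7+\delta)\| .
\]
That is, $\|c^6c^7\|=\|\tilde c^6\tilde c^7\|$. Also $c^3=\tilde c^3$. So it
suffices to prove
\begin{equation}\label{eq:ratio}
 \frac{c^1c^2}{\tilde c^1\tilde c^2}\cdot
 \frac{c^4/c^6}{\tilde c^4/\tilde c^6}\cdot
 \frac{c^5/c^7}{\tilde c^5/\tilde c^7}=1 .
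\end{equation}

For $a\in A$, the function $\chi_a(\xi,s)=G(\xi;s+a)/G(\xi;s)$ is a
character of $R$. This is Lemma~\ref{lem:characters} for
$\one_R(\xi,s)G(\xi;s+a)$ with column variable $a$. For $u,u'\in R_{\xi_1}$
and $v\in R_{\xi_3}$, we have
\begin{align*}
 (\xi_1,u')&=m^*\bigl((\xi_1,u),(\xi_2,u-\delta),(\xi_2,u'-\delta)\bigr),\\
 (\xi_4,v+\delta)&=m^*\bigl((\xi_1,u),(\xi_2,u-\delta),(\xi_3,v)\bigr).
\end{align*}
Hence the quantity
\[
 \beta(a)=\frac{\chi_a(\xi_1,u)}{\chi_a(\xi_2,u-\delta)}
 =\frac{\chi_a(\xi_4,v+\delta)}{\chi_a(\xi_3,v)}
\]
is independent of $u$ and $v$. The identity
$\chi_{a+b}(\xi,s)=\chi_a(\xi,s+b)\chi_b(\xi,s)$ gives
$\beta(a+b)=\beta(a)\beta(b)$. The three factors in \eqref{eq:ratio} are
$\beta(\lambda)$, $\beta(g)$, and $\beta(g')^{-1}$, as we see by taking
$u=s^1-\lambda$, $u=s^6$, and $v=s^7$, respectively. Their product is one
because $\lambda+g=g'$.
\end{proof}

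\subsection{A quotient with no recorded group}

\begin{lemma}
If no group structure on $S$ is recorded and \eqref{eq:goal} fails, one can
find a sound refinement in polynomial time.
\end{lemma}

\begin{proof}
We describe three polynomial-time steps, and stop as soon as one of them
makes a discovery or another refinement. We then show that \eqref{eq:goal}
holds if none does. Let $R=\Phi_G$, let $R_s$ be its fiber over $s$, and put
$T=\{s:R_s\ne\varnothing\}$.

\emph{Step 1: the relation $T$.}
Unfold the definition of $R$ into a list $Y_1,\dots,Y_r=R$ of polynomial
length, containing only relations on which $R$ depends. Each $Y_h$ has $s$
as a parameter and is of one of three kinds:
\begin{enumerate}
\item a sort, or a product or projection of earlier relations;
\item an earlier relation with one added constraint, which is an equality
or the support of a function in $\cF^+$;
\item the support of $\sum_yF$, where $F$ is a summand in
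\eqref{eq:program} and $\Phi_F$ occurs earlier.
\end{enumerate}
Let $T_h$ be the set of $s$ at which $Y_1,\dots,Y_h$ are all nonempty. These
sets are invariant, $T_0=S^J$, and $T_r=T$. We represent each in turn as a
product of diagonals.

In case~(1), $T_h=T_{h-1}$. In case~(2), for $s\in T_{h-1}$ let $\psi(s)$ be
the projection of the earlier relation onto the scope of the new constraint.
In case~(3), let $\psi(s)$ be the set of normalized rows of $F$ at $s$.
Lemmas~\ref{lem:frames} and~\ref{lem:programs} compute $\psi(s)$, and
$\psi(s)$ determines whether $s\in T_h$.

In both cases the sets $\psi(s)$ are the fibers of an invariant relation. In
case~(3), this relation is between $s$ and the row classes of $F$, where $s$
is counted among the row variables. By rectangularity the fibers are equal
or disjoint, so the kernel of $\psi$ is pp-definable and hence invariant.
The number of fibers is at most the size of the constraint's table in
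case~(2). It is at most $q$ in case~(3), by Lemma~\ref{lem:characters}.

Apply Lemma~\ref{lem:index} on $T_{h-1}=S^I$. We obtain
$T_h=T'\times S^{I\setminus L}$ with a listed invariant relation
$T'\subseteq S^L$. If all its coordinate projections equal $S$, apply
Lemma~\ref{lem:listed}. Suppose instead that its projection $S'$ to some
$j\in L$ is a proper subset of $S$. The seven parameter vectors on a nonzero
side of \eqref{eq:goal} lie in $T\subseteq T_h$. The tuples $j$ and $\pi(j)$
have the same set of entries, so all these entries lie in $S'$. By the
definition of $J$, one of the two tuples is $\bar t$ for some $t$ with
$D_t=B$. Replacing $D_t$ by the union of the blocks in $S'$ is a sound
refinement.

We may now identify $T$ with $S^I$.

\emph{Step 2: the coordinates determined by $x$ and $z$.}
For a set $V$ of variables from $(x,z)$, write $s\sim_Vs'$ if $R_s$ and
$R_{s'}$ have the same projection to $V$. By rectangularity, it is enough
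that these projections meet. So $\sim_V$ is an invariant equivalence
relation on $T$. Given an assignment $\nu$ to $V$ that extends to $R$, we
can compute a set $I_V\subseteq I$ such that $\sim_V$ is agreement on $I_V$.
We can also compute the common value of $s_{I_V}$ over the $s$ for which
$\nu$ extends to $R_s$.

To do so, add the variables one at a time, starting from
$I_\varnothing=\varnothing$. If the claim holds for $V$, the relevant
parameters form a set $\{c\}\times S^{I\setminus I_V}$. On this set, let
$\psi(s)$ be the set of values of the next variable in the extensions of
$\nu$ to $R_s$. It has at most $q$ values, and its kernel is the restriction
of the next equivalence relation. Lemma~\ref{lem:index} gives a set $L$. By
\eqref{eq:translate}, the next equivalence relation is agreement on
$I_V\cup L$. Enumerating $S^L$ finds the required value.

Write $I_x,I_z,I_{xz}$ for the sets obtained from $x$, $z$, and $(x,z)$. Let
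$R^0$ be the projection of $R$ to $(x,z)$. There are functions
$h_i:R^0\to S$ for $i\in I_{xz}$, which we can evaluate, such that
\begin{equation}\label{eq:support}
 R=\{(x,z;s):(x,z)\in R^0,\ s\in T,\ s_i=h_i(x,z)\text{ for }i\in I_{xz}\}.
\end{equation}
The function $h_i$ depends only on $x$ if $i\in I_x$, and only on $z$ if
$i\in I_z$.

Suppose that $i\in I_{xz}\setminus(I_x\cup I_z)$. Fix a point
$(x^*,z^*;s)\in R$, and put $o=s_i$. Changing $s_i$ preserves the
projections of $R_s$ to $x$ and to $z$. For all $a,b\in S$, we can therefore
find $x_a,z_b$ with $h_i(x_a,z^*)=a$ and $h_i(x^*,z_b)=b$. Applying $m^*$
gives $(x_a,z_b)\in R^0$ and $h_i(x_a,z_b)=m^*(a,o,b)$. Thus we can list the
pp-definable relation
\[
 \{(h_i(x,z^*),h_i(x^*,z),h_i(x,z))\}=\{(a,b,m^*(a,o,b)):a,b\in S\},
\]
where $x,z$ range over the values for which the left side is defined. Its
first two coordinates are independent. They determine the third, which
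depends on both. So it is not a product of diagonals, and
Lemma~\ref{lem:listed} makes a discovery. We may assume that
$I_{xz}=I_x\cup I_z$.

\emph{Step 3: the remaining coordinates.}
Let $i\in I\setminus I_{xz}$. By \eqref{eq:support}, $R=Y\times S$, where
the second factor is coordinate $i$. Write $G(y,a)$ accordingly. The
functions $\chi_{ab}(y)=G(y,a)/G(y,b)$ are characters of $Y$. Put
\[
 \Theta=\{(a,b,c,e)\in S^4:\chi_{ab}\chi_{ce}\text{ is constant}\}.
\]
This relation is invariant. Up to the order of its coordinates, it is the
row equivalence of $G(y,a)G(y,c)$ with rows $(a,c)$ and columns $y$.

To list $\Theta$, fix $o\in S^{I\setminus\{i\}}$. Let $\Sigma\subseteq Y$
consist of a frame of the fiber over $o$, and one point over each vector
that differs from $o$ in one coordinate. We claim that a character $\chi$
that is constant on $\Sigma$ is constant on $Y$. It is constant on the fiber
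over $o$, since the frame generates this fiber under $m^*$. If $y,y'$ lie in
one fiber and $y_0$ lies over $o$, then $m^*(y_0,y,y')$ lies over $o$. Hence
$\chi(y)=\chi(y')$. So $\chi$ induces a character of $S^{I\setminus\{i\}}$
that is constant on the axes through $o$. These axes generate the product
under $m^*$, which proves the claim.

The relation $\Theta$ contains all tuples $(a,a,c,c)$ and $(a,b,b,a)$, so
each of its binary projections is $S^2$. Lemma~\ref{lem:listed} therefore
makes a discovery unless $\Theta=S^4$. In that case every $\chi_{ab}$ is
constant.

\emph{Conclusion.}
Suppose that all three steps finish. Fix an element of $S$, and let
$G_0(x,z)$ be the sum of $G(x,z;s)$ over the $s\in T$ whose coordinates in
$I\setminus I_{xz}$ all equal this element. The function $G_0$ is invariant.
By Step~3, there are nowhere-zero functions $u_i$ on $S$ with
\begin{equation}\label{eq:factor}
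 G(x,z;s)=G_0(x,z)\prod_{i\in I\setminus I_{xz}}u_i(s_i)
 \qquad\text{on }R.
\end{equation}

Consider a nonzero side of \eqref{eq:goal}. Its parameter vectors lie in
$T$. So do those of the other side, because $\pi$ commutes with permutations
of $S$. Also $\xi_1,\xi_2,\xi_3\in R^0$, and hence $\xi_4\in R^0$. If
$i\in I_x$, then $(h_i(\eta^l))_l=(h_i(\tilde\eta^l))_l$ has the form
$(a,a,b,a,b,a,b)$, which $\pi$ fixes. If $i\in I_z$, these two tuples have
the forms $(a,b,b,a,b,a,b)$ and $(a,b,b,b,a,b,a)$, which $\pi$ exchanges. By
\eqref{eq:support}, all fourteen points in \eqref{eq:goal} lie in $R$, and
\eqref{eq:factor} applies to them.

On each tuple, $\pi$ either does nothing or exchanges the fourth entry with
the fifth and the sixth with the seventh. Hence each $u_i$ contributes
equally to both sides. The contributions of $G_0$ are equal by
Lemma~\ref{lem:invariant}(4). Thus \eqref{eq:goal} holds, a contradiction.
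\end{proof}

This completes the proof of Proposition~\ref{prop:extension}.

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:structure} and Lemma~\ref{lem:field}, it suffices to
find a certificate over $\FF_{p^2}$ or to determine that none exists. Start
with $D_t=D$ for every $t$, and perform the following steps.
\begin{enumerate}
\item Close the state: while a known set $C$ and a tuple $t\in C^7$ have
$D_t\not\subseteq C$, replace $D_t$ by $D_t\cap C$.
\item Starting with the identity on $X_0$, apply
Proposition~\ref{prop:extension} for $i=1,\dots,n$. If it returns a
refinement, update the state and return to step~1.
\item Check that the resulting permutation of $X_n=D^7$ is a certificate,
and accept if it is.
\end{enumerate}
Suppose that a certificate exists. Then the state is always sound. Each of
the $q^7$ sets $D_t$ shrinks fewer than $q$ times, so at most $q^8$ distinct
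sets occur. For each of them, the partition is coarsened fewer than $q$
times, and a group structure is recorded at most once. After a group
structure is recorded, the stage for that set makes no further refinement.
There are therefore $O(q^9)$ restarts, each with at most $q^7$ stages, and
the procedure accepts within a fixed polynomial time bound.

On an arbitrary input, run the procedure for that many steps, and reject
unless it has accepted. Acceptance is always correct because of step~3. The
certificate $\sigma$ is also a certificate for the original complex-valued
functions. By Lemma~\ref{lem:invariant}, $m_\sigma$ then satisfies the
Mal'tsev polymorphism condition.
\end{proof}

\begin{remark}[Lists of nonzero entries]\label{rem:lists}
Theorem~\ref{thm:main} also holds when the domain and the nonzero entries of
each function are listed, as in~\cite{DR}. Let $D'$ be the disjoint union of
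$D$ and the sets $\Phi_f$. On $D'$, take the indicator of $D$, the unary
functions $u\mapsto f(u)$ supported on $\Phi_f$, and the graphs of the
coordinate maps $\Phi_f\to D$. These functions have tables of polynomial
size. A certificate for them permutes $D^7$ and each $\Phi_f^7$, commutes
with the coordinate maps, and preserves the weights. It therefore restricts
to a certificate for $\cF$. Conversely, a certificate for $\cF$ acts on each
$\Phi_f^7$ position by position. On tuples that meet several parts of $D'$,
extend it by exchanging the two sides of the second line of \eqref{eq:pins}
and fixing the other tuples. All the new tensor powers vanish when such a
tuple is an argument, so this extension is a certificate.
\end{remark}

\section{The degree restriction}\label{sec:degree}

\begin{proof}[Proof of Corollary~\ref{cor:degree}]
We use the filter of Liu and Meng~\cite{LM}. Let $\omega$ be a primitive
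$d$th root of unity. For $f\in\cF$, define a function on $D\times\ZZ/d\ZZ$
by
\[
 \hat f((a_1,c_1),\dots,(a_r,c_r))
 =f(a_1,\dots,a_r)\,\omega^{c_1+\dots+c_r},
\]
and let $\hat\cF$ be the set of these functions. Consider an instance with
$h$ summed variables that generates $F$ over $\cF$ and $\hat F$ over
$\hat\cF$. If the degree of some summed variable is not divisible by $d$,
then $\hat F=0$. Otherwise
\begin{equation}\label{eq:filter}
 \hat F((a_i,c_i)_i)=d^h\,F((a_i)_i)\,\omega^{\sum_i\deg(x_i)c_i},
\end{equation}
where $x_i$ ranges over the retained variables. In this case, gluing $d$
copies of the instance shows that $F^d\in W^d_\cF$.

Assume $\BR^d(\cF)$. Then $|F|^d$ is block-rank one, and hence so are $|F|$
and $|\hat F|$. Thus $\BR(\hat\cF)$ holds, and Theorem~\ref{thm:structure}
gives $\BO(\hat\cF)$.

Assume $\BO(\hat\cF)$, and let $F\in W^d_\cF$. By \eqref{eq:filter}, the
rows of $\hat F$ are the rows of $F$, scaled by $d^h$ and with every entry
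repeated $d$ times. So $F$ satisfies both clauses of
Definition~\ref{def:conditions}, and $\BO^d(\cF)$ holds.

Finally, $\BO^d(\cF)$ implies $\BR^d(\cF)$. By Theorem~\ref{thm:LM}, the
conditions $\CC^d(\cF)$, $\BR^d(\cF)$, and $\CC(\hat\cF)$ are therefore
equivalent. A table of size $q^r$ becomes one of size
$(qd)^r\le(q^r)^{1+\log_2d}$. For fixed $d$, Theorem~\ref{thm:main} thus
decides $\CC(\hat\cF)$ in polynomial time.
\end{proof}

\end{document}
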